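\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{anysize}
\marginsize{2cm}{2cm}{1.5cm}{1.5cm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathop{\mathrm{CAT}}}
\newcommand{\lmink}{\mathop{\underline{\mathcal M}}\nolimits}
\newcommand{\haus}{\mathcal H}
\newcommand{\rect}{\mathcal R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\kappa}{\varkappa}

\title[Waist for the Hausdorff measure]{Waist of balls and spheres for the Hausdorff measure and arbitrary targets}
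\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q20, 53C20, 53C23}

\begin{document}

\begin{abstract}
We prove the tight waist inequality for balls in $\mathrm{CAT}(\kappa)$ manifolds with the fibers measured by the Hausdorff measure or by the lower Minkowski content. It holds for all continuous maps to all spaces of the appropriate covering dimension, and we describe the equality case. In particular, we obtain the tight Hausdorff measure version of the waist of the sphere theorem. The same method proves Gromov's waist conjecture for manifolds of sectional curvature at least $1$.
\end{abstract}

\maketitle

\section{Introduction}

By Gromov's waist of the sphere theorem~\cite{grom2003,mem2009,karvol2013}, every continuous map $f$ from the unit sphere $\mathbb S^n$ to an $(n-k)$-dimensional manifold has a fiber such that
\[
\vol \nu_r(f^{-1}(y)) \ge \vol \nu_r(\mathbb S^k)\quad\text{for all } r>0 .
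\]
Throughout the paper $0<k<n$ and $\nu_r$ is the closed $r$-neighborhood. We write $v_m$ for the volume of the Euclidean unit $m$-ball and $w_m$ for the volume of $\mathbb S^m$. Letting $r$ tend to zero, one sees that the \emph{lower Minkowski content}
\[
\lmink_k X = \liminf_{r\to+0}\frac{\vol\nu_r(X)}{v_{n-k}r^{n-k}}
\]
of this fiber is at least $w_k$. For regular maps this estimate goes back to Almgren; see the essay~\cite{guth2014}.

Gromov asked for the waist of balls in symmetric spaces~\cite[2.6]{gromov2014}, and Akopyan and Karasev~\cite{ak2017,ak2020} found it in constant curvature. Let $B^k_\kappa(R)$ be the ball of radius $R$ in the $k$-dimensional model space of curvature $\kappa$. They proved that a continuous map from $B^n_\kappa(R)$ to an $(n-k)$-dimensional manifold has a fiber of lower Minkowski content at least $\vol B^k_\kappa(R)$, which is tight. For balls in $\CAT(\kappa)$ manifolds they obtained this bound for the upper Minkowski content and conjectured it for the lower one.

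These results have two limitations. First, they do not bound the Hausdorff measure $\haus^k$ of the fiber, which can be much smaller than the Minkowski content. Gromov~\cite{grom1983} gave such a bound for the sphere with a non-tight constant. The tight constant is known in special cases, such as $k=n-1$ or odd maps, and the general case is stated as an open problem in~\cite{ahk2019}. Second, the Borsuk--Ulam argument behind these results needs the target to be a manifold. For maps of the cube to polyhedra, non-tight bounds were obtained in~\cite{ahk2019}.

We remove both limitations. Below, $Y$ always denotes \emph{an arbitrary Hausdorff space of covering dimension at most $n-k$}, for example a polyhedron.

\begin{theorem}
\label{theorem:ball}
Let $B$ be the closed ball of radius $R$ centered at a point $o$ of a complete $n$-dimensional Riemannian manifold. Assume that the sectional curvature on $B$ is at most $\kappa$, that the injectivity radius at $o$ is at least $R$, and that $\kappa R^2\le\pi^2$. Then for every continuous map $f:B\to Y$ there is $y\in Y$ with
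\[
\haus^k(f^{-1}(y))\ge \vol B^k_\kappa(R)\quad\text{and}\quad \lmink_k f^{-1}(y)\ge \vol B^k_\kappa(R).
\]
If $\kappa R^2<\pi^2$, then for this $y$ either both inequalities are strict, or the fiber contains a totally geodesic $k$-disc centered at $o$ and isometric to $B^k_\kappa(R)$.
\end{theorem}

The assumptions hold for every ball with $\kappa R^2\le\pi^2$ in a $\CAT(\kappa)$ manifold, understood in the sense of triangle comparison. So the theorem proves the conjecture of~\cite{ak2020}, and the case $\kappa=1$, $R=\pi$ gives its version for whole $\CAT(1)$ manifolds. The core case is the sphere:

\begin{theorem}
\label{theorem:sphere}
Every continuous map $f:\mathbb S^n\to Y$ has a fiber that either contains a great $k$-sphere or has Hausdorff $k$-measure greater than $w_k$.
\end{theorem}

Theorem~\ref{theorem:ball} also answers Gromov's question in some further symmetric spaces. By the \emph{$k$-waist} we mean the infimum, over continuous maps to spaces $Y$ as above, of the supremum of $\haus^k$ of the fibers.

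\begin{corollary}
\label{corollary:symmetric}
In a symmetric space of noncompact type and rank at least $k$, the $k$-waist of a ball of radius $R$ equals $v_kR^k$. In the complex, quaternionic or octonionic hyperbolic space $\mathbb KH^m$ with curvature in $[-4,-1]$ and $m\ge k$, it equals $\vol B^k_{-1}(R)$.
\end{corollary}

We do not determine the waists of these balls for larger $k$.

\subsection{Results on positively curved manifolds}

Gromov conjectured that the waist of the sphere theorem extends, for normalized volumes, to manifolds of sectional curvature at least $1$; see~\cite{grom2003} and the formulation in~\cite{mem2013}. Memarian~\cite{mem2013} treated the limit $r\to 0$ for smooth maps to $\mathbb R^{n-k}$, using the Almgren--Pitts theory and the Heintze--Karcher inequality. We prove the conjecture for closed manifolds, again with arbitrary targets and with a Hausdorff measure bound.

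\begin{theorem}
\label{theorem:positive}
Let $M$ be a closed connected $n$-dimensional Riemannian manifold of sectional curvature at least $1$. For every continuous map $f:M\to Y$ there is $y\in Y$ such that
\[
\frac{\vol\nu_r(f^{-1}(y))}{\vol M}\ge\frac{\vol\nu_r(\mathbb S^k)}{\vol\mathbb S^n}\quad\text{for all } r>0,
\qquad\text{and}\qquad
\frac{\haus^k(f^{-1}(y))}{\vol M}\ge\frac{\vol \mathbb S^k}{\vol \mathbb S^n}.
\]
\end{theorem}

\subsection{Outline of the paper}

We use neither the Borsuk--Ulam theorem nor the earlier waist theorems. Instead we consider supersolutions of the equation
\[
\partial_t u=\text{the sum of the $k$ largest eigenvalues of }\nabla^2u .
\]
They form a convex cone, so barriers for different fibers can be glued by a partition of unity on any target. The equation is a convex relative of the level set equation of Ambrosio and Soner for the mean curvature flow in arbitrary codimension~\cite{as1996}, whose connection with martingales was found by Soner and Touzi~\cite{st2003}.

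In Section~\ref{section:notation} we define \emph{persistent} sets, those having no barrier, and describe them by duality. In Section~\ref{section:fiber} we show that some fiber is persistent. Section~\ref{section:hausdorff} estimates the Hausdorff measure of persistent sets in the sphere. In Section~\ref{section:radial} we pass to balls by the radial map of Gromov~\cite{grom2010} and Akopyan--Karasev~\cite{ak2020}. Section~\ref{section:positive} proves Theorem~\ref{theorem:positive}.

\section{Notation and first observations}
\label{section:notation}

\subsection{Measuring a fiber}

For a bounded Borel set $X$ in a complete Riemannian manifold, put $\rect_k(X)=\infty$ if $X$ is not $\sigma$-finite for $\haus^k$. Otherwise let $\rect_k(X)$ be the supremum of $\haus^k(E)$ over countably $k$-rectifiable Borel sets $E\subseteq X$.

Call a set \emph{tame} if it is a finite disjoint union of compact subsets of $k$-dimensional $C^1$ submanifolds. The Minkowski content of a tame set exists and equals its Hausdorff measure (apply \cite[3.2.39]{federer} in almost isometric charts). Every countably rectifiable Borel set is exhausted in measure by tame subsets. Also, covering $X$ by balls centered at a maximal $r$-separated subset shows that $\lmink_kX<\infty$ implies $\haus^k(X)<\infty$. Hence
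\begin{equation}
\label{eq:rect}
\rect_k(X)\le\min\{\haus^k(X),\lmink_k X\},
\end{equation}
and it suffices to estimate $\rect_k$ from below.

\subsection{Barriers and diffusions}

Let $M$ be a closed connected $n$-dimensional Riemannian manifold, which we embed isometrically in some $\mathbb R^N$. Let $G$ be the compact space of pairs $(x,P)$, where $P\subset T_xM$ is a $k$-plane, identified with the orthogonal projection onto it. For a smooth function $u(x,t)$ put
\[
L_Pu=\partial_tu-\tr_P\nabla^2u ,
\]
where $\tr_P$ is the trace of the restriction to $P$. We call $u$ a \emph{supersolution} if $L_Pu\ge0$ for all $(x,P)\in G$ and all $t$. Note that
\begin{equation}
\label{eq:chain}
L_P\chi(u)=\chi'(u)L_Pu-\chi''(u)|P\nabla u|^2 .
\end{equation}

\begin{definition}
A \emph{barrier} for a closed set $F\subseteq M$ is a supersolution on $M\times[0,\infty)$ that is positive on $F\times\{0\}$ and vanishes identically for large $t$. A closed set is \emph{persistent} if it has no barrier.
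\end{definition}

\begin{definition}
A \emph{diffusion} on a time interval is a weakly continuous family of probability measures $\mu_t$ on $M$, together with a measurable family of measures $V_t$ on $G$ projecting to $\mu_t$ for almost all $t$, such that for all smooth $u$ and all $a\le b$ in the interval
\begin{equation}
\label{eq:diffusion}
\int u(\cdot,b)\,d\mu_b-\int u(\cdot,a)\,d\mu_a=\int_a^b\!\!\int L_Pu\;dV_t\,dt .
\end{equation}
\end{definition}

One may think of $\mu_t$ as the law at time $-t$ of a Brownian particle that moves along freely chosen $k$-planes, but we will not use any probability theory.

\begin{lemma}
\label{lemma:duality}
\emph{(a)} Let $F,F'\subseteq M$ be nonempty closed sets. Suppose that no supersolution on $M\times[0,T]$ is positive on $F\times\{0\}$ and negative on $F'\times\{T\}$. Then there is a diffusion on $[0,T]$ with $\supp\mu_0\subseteq F$ and $\supp\mu_T\subseteq F'$.

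\emph{(b)} If $F$ is persistent, then there is a diffusion on $[0,\infty)$ with $\supp\mu_0\subseteq F$.
\end{lemma}

\begin{proof}
(a) The triples $(u(\cdot,0),\,L_Pu,\,-u(\cdot,T))$ form a linear subspace of $C(F)\oplus C(G\times[0,T])\oplus C(F')$ that misses the open cone of positive triples. The Hahn--Banach theorem gives nonnegative measures $\mu,V,\mu'$, not all zero, with
\[
\int u(\cdot,0)\,d\mu+\int L_Pu\;dV=\int u(\cdot,T)\,d\mu'\quad\text{for all smooth }u.
\]
Taking $u$ independent of $x$, we see that $\mu$ and $\mu'$ have the same mass $m$ and that $V$ projects to $m\,dt$. So $m>0$, and we normalize $m=1$ and write $V=V_t\,dt$.

Now take $u=\phi(x)\eta(t)$. We find that $\int\phi\,dV_t$ agrees almost everywhere with a Lipschitz function of $t$, whose derivative is $-\int\tr_P\nabla^2\phi\,dV_t$ and whose end values are $\int\phi\,d\mu$ and $\int\phi\,d\mu'$. These functions define the measures $\mu_t$. Then \eqref{eq:diffusion} holds for products, and hence for all $u$.

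(b) Suppose a supersolution $u$ is positive on $F\times\{0\}$ and negative on $M\times\{T\}$. Let $\eta(t)$ be a smooth nonincreasing cutoff that drops from $1$ to $0$ just before $T$, where $u<0$. Then $\eta u$ is a barrier, which is impossible. So (a) applies with $F'=M$ for every $T$. The Lipschitz constants above do not depend on $T$, and a weak subsequential limit as $T\to\infty$ is the required diffusion.
\end{proof}

For a diffusion on $[0,\infty)$ put $F_t=\supp\mu_t$, and let $\mathcal F$ be the closure of $\bigcup_tF_t\times\{t\}$. By weak continuity, $\mathcal F$ is the support of the measure $\mu_t\,dt$.

\begin{lemma}
\label{lemma:avoidance}
\emph{(a)} For a supersolution $u$, the value $\min_{F_t}u(\cdot,t)$ does not decrease in $t$.

\emph{(b)} The slice of $\mathcal F$ at $t=0$ is $F_0$.

\emph{(c)} Let $u$ be smooth near $(x_0,t_0)\in\mathcal F$, where $t_0>0$, and let $u|_{\mathcal F}$ have a local maximum there. Then $L_Pu\ge0$ at $(x_0,t_0)$ for some $P$ with $P\nabla u=0$.
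\end{lemma}

\begin{proof}
(a) Let $m$ be the minimum at time $a$. Take a smooth concave nondecreasing $\chi$ that vanishes exactly on $[m,\infty)$. By \eqref{eq:chain}, $\chi(u)\le 0$ is a supersolution. So $\int\chi(u)\,d\mu_b\ge0$ for $b\ge a$, which means that $u\ge m$ on $F_b$.

(b) Apply (a) to $Ct-\phi(x)$, where $\phi\ge0$ is smooth and vanishes exactly on $F_0$, and $C$ is large.

(c) Assume the contrary and normalize $u(x_0,t_0)=0$. By \eqref{eq:chain} and the compactness of the Grassmannian, for large $A$ the function
\[
w=u+Au^2-\bigl(\dist(x,x_0)^2+(t-t_0)^2\bigr)^2
\]
satisfies $L_Pw<0$ for all $P$ in a small neighborhood $O$ of $(x_0,t_0)$. Shrinking $O$, we also have $w<-2\delta$ on $\mathcal F\cap\partial O$ for some $\delta>0$. Take a smooth convex nondecreasing $\chi$ that vanishes on $(-\infty,-\delta]$ and has $\chi'(0)>0$. The function $\chi(w)$, extended by zero outside $O$, agrees near $\mathcal F$ with a smooth function supported in $O$. By \eqref{eq:diffusion}, $L_P\chi(w)$ has zero integral. But it is nonpositive over $\mathcal F$ and negative near $(x_0,t_0)$, a contradiction.
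\end{proof}

\section{Existence of a persistent fiber}
\label{section:fiber}

The dimension of the target is used only in the following general position lemma. The idea is familiar from Morse index estimates for min-max critical points~\cite{ls1988}.

\begin{lemma}
\label{lemma:selection}
Let $Z$ be a finite simplicial complex of dimension at most $q=n-k$, and let $s:Z\to M$ be Lipschitz. Let a vector $b(z)\in T_{s(z)}M$ and a symmetric operator $H(z)$ on $T_{s(z)}M$ be Lipschitz in $z$. Then for every $\delta>0$ there is a Lipschitz field of unit vectors $e(z)\in T_{s(z)}M$ with
\[
\langle b,e\rangle\le\delta,\qquad \langle He,e\rangle\le\lambda+\delta,\qquad\text{where }\lambda=\frac1k\max_P\tr_PH .
\]
\end{lemma}

\begin{proof}
At least $n-k+1=q+1$ eigenvalues of $H$ do not exceed $\lambda$. Let $S(z)$ be the positive part of the operator $\lambda+\delta-H$ on $T_{s(z)}M$, extended to $\mathbb R^N$ by zero on the normal space. It has at least $q+1$ eigenvalues not less than $\delta$. It is Lipschitz in $z$, because taking the positive part is the metric projection onto the convex cone of nonnegative operators.

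Call $\xi\in\mathbb R^N$ with $|\xi|\le\delta$ \emph{bad} if $S(z)(b(z)+\xi)=0$ for some $z$. Cover $Z$ by $O(r^{-q})$ balls of radius $r$ with centers $z_j$. A bad $\xi$ satisfies $|S(z_j)(b(z_j)+\xi)|=O(r)$ for some $j$, and for each $j$ this confines $\xi$ to a set of volume $O(r^{q+1})$. So the bad vectors have measure $O(r)$ for every $r$, that is, measure zero.

Take $\xi$ that is not bad, and put $e=-S(b+\xi)/|S(b+\xi)|$. Since $S\ge0$, we have $\langle b+\xi,e\rangle\le0$, which gives the first inequality. The second holds because $e$ lies in the image of $S$.
\end{proof}

\begin{theorem}
\label{theorem:fiber}
Let $X$ be a compact space and let $f:X\to Y$ and $g:X\to M$ be continuous. Suppose that $g$ has a coincidence point with every null-homotopic map $X\to M$. Then $g(f^{-1}(y))$ is persistent for some $y\in Y$.
\end{theorem}

The assumption holds when $g$ is the identity of $M$, by the Lefschetz fixed point theorem. It also holds when $M=\mathbb S^n$ and $g$ is not null-homotopic, since a map having no coincidence with $g$ is homotopic to $-g$.

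\begin{proof}
Suppose that every set $g(f^{-1}(y))$ has a barrier. Replace $Y$ by the compact set $f(X)$. By compactness, a barrier for $g(f^{-1}(y))$ also serves for all nearby $y$. So there are a finite open cover $\{U_i\}$ of $Y$ of multiplicity at most $n-k+1$ and barriers $u_i$ with $u_i(g(x),0)>0$ whenever $f(x)\in U_i$.

A subordinate partition of unity gives a map $\psi$ from $Y$ to the nerve $Z$ of the cover, and $\dim Z\le n-k$. For $z\in Z$ with barycentric coordinates $z_i$, the function $u_z=\sum z_iu_i$ is a supersolution. For some $c>0$ we have
\begin{equation}
\label{eq:positive}
u_{\psi(f(x))}(g(x),0)\ge c\quad\text{for all }x\in X .
\end{equation}

Choose $T$ such that all $u_i$ vanish for $t\ge T$, and put $\tau=T/m$ for a large integer $m$. We construct Lipschitz maps $s_m,s_{m-1},\dots,s_0:Z\to M$, starting from a constant map $s_m$. (The steps resemble the game of Kohn and Serfaty~\cite{ks2006}.) Given $s_j$, let $b$ and $H$ be the gradient and the Hessian of $u_z$ at $(s_j(z),j\tau)$. Take $e$ from Lemma~\ref{lemma:selection} with $\delta=\tau$, and put
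\[
s_{j-1}(z)=\exp_{s_j(z)}\bigl(\sqrt{2k\tau}\,e(z)\bigr).
\]
Since $u_z$ is a supersolution, $k\lambda\le\partial_tu_z$, and Taylor's formula gives
\[
u_z(s_{j-1}(z),(j-1)\tau)-u_z(s_j(z),j\tau)
=\sqrt{2k\tau}\,\langle b,e\rangle+k\tau\langle He,e\rangle-\tau\partial_tu_z+O(\tau^{3/2})\le C\tau^{3/2}.
\]
The constant $C$ depends on the functions $u_i$, but not on the maps $s_j$. Summing over $j$, we get $u_z(s_0(z),0)\le CT\sqrt\tau<c$ for all $z$, if $m$ is large.

By \eqref{eq:positive}, $s_0(\psi(f(x)))\ne g(x)$ for all $x$. But $s_0$ is homotopic to the constant map $s_m$ by construction, so this contradicts the assumption on $g$.
\end{proof}

\section{Hausdorff measure of persistent sets}
\label{section:hausdorff}

We first show that the initial measure of a diffusion has a $k$-dimensional density at every point. The computation is that of Huisken's monotonicity formula~\cite{huisken1990}. We write $B_p(r)$ for the closed metric ball and $C$ for constants depending only on $M$.

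\begin{lemma}
\label{lemma:density}
For every diffusion on $[0,T]$, where $T\le1$, and every $p\in M$, the limit
\[
\Theta(p)=\lim_{r\to+0}\frac{\mu_0(B_p(r))}{v_kr^k}
\]
exists and is at most $CT^{-k/2}$.
\end{lemma}

\begin{proof}
Put $\gamma_\theta(x)=(4\pi\theta)^{-k/2}e^{-|x-p|^2/4\theta}$, using the distance of $\mathbb R^N$. Let $\mathbf h(x,P)$ be the trace over $P$ of the second fundamental form of $M\subset\mathbb R^N$. For $s\ge 0$ and $\theta=s+t>0$, a direct computation gives
\[
L_P\gamma_{s+t}=D_s+E_s,\qquad
D_s=\frac{|P^\perp(x-p)|^2}{4\theta^2}\,\gamma_\theta,\qquad
E_s=\frac{\langle x-p,\mathbf h\rangle}{2\theta}\,\gamma_\theta ,
\]
where $P^\perp$ is the complement of $P$ in $\mathbb R^N$. Since $\mathbf h\perp P$, we have $D_s+E_s\ge-\frac14|\mathbf h|^2\gamma_\theta$. Thus $e^{Ct}\gamma_{s+t}$ is a supersolution. Applying this to the diffusion started at time $t$ and comparing with time $T$, we obtain
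\begin{equation}
\label{eq:gauss-bound}
\int\gamma_\theta\,d\mu_t\le CT^{-k/2}\quad\text{for all }\theta>0\text{ and }t\le T/2 .
\end{equation}

We claim that the quantity
\[
\int\gamma_s\,d\mu_0=\int\gamma_{s+T/2}\,d\mu_{T/2}-\int_0^{T/2}\!\!\int(D_s+E_s)\,dV_t\,dt
\]
has a limit as $s\to+0$. The first term on the right converges. The vector $\mathbf h$ is normal to $M$ and $p\in M$, so $|\langle x-p,\mathbf h\rangle|\le C|x-p|^2$ and $|E_s|\le C\gamma_{2\theta}$. By \eqref{eq:gauss-bound} and bounded convergence in $t$, the integral of $E_s$ converges. Hence the integrals of $D_s$ are bounded, and $D_0$ is integrable by Fatou's lemma.

Fix $\Lambda>0$. On the set $\{s|x-p|^2\le\Lambda t^2\}$ we have $D_s\le e^{\Lambda/4}D_0$. By dominated convergence, the integral of $D_s$ over this set tends to the full integral of $D_0$. On the complement we have
\[
D_s\le\frac C\theta\,e^{-|x-p|^2/16\theta}\gamma_{2\theta}\le\frac C\theta\,e^{-\Lambda t^2/16s\theta}\gamma_{2\theta}.
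\]
By \eqref{eq:gauss-bound} and the substitution $t=s\tau$, the complement contributes at most
\[
CT^{-k/2}\int_0^\infty e^{-\Lambda\tau^2/16(1+\tau)}\frac{d\tau}{1+\tau}.
\]
This does not depend on $s$ and tends to zero as $\Lambda\to\infty$, which proves the claim.

Call the limit $\Theta$, and put $\alpha(\ell)=\mu_0\{|x-p|^2\le\ell\}$. We have shown that $(4\pi s)^{-k/2}\int e^{-\ell/4s}d\alpha(\ell)\to\Theta$. Karamata's Tauberian theorem~\cite[XIII.5]{feller} then gives $\ell^{-k/2}\alpha(\ell)\to v_k\Theta$ as $\ell\to+0$; for $\Theta=0$ this is immediate. The intrinsic and Euclidean distances from $p$ are asymptotically equal, so $\Theta$ is the density. The bound follows from \eqref{eq:gauss-bound}.
\end{proof}

We now use Preiss's theorem~\cite{preiss1987}, see also \cite[Chapter 17]{mattila}: \emph{if the $k$-density $\Theta$ of a finite Borel measure on $\mathbb R^N$ exists and is positive and finite almost everywhere, then the measure equals $\Theta\,\haus^k|_E$ for a countably $k$-rectifiable Borel set $E$.}

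\begin{corollary}
\label{corollary:rectifiable}
If $\mu_0$ is supported in a closed set $F$ with $\rect_k(F)<\infty$, then $\mu_0=\Theta\,\haus^k|_E$ for a countably $k$-rectifiable Borel set $E\subseteq F$.
\end{corollary}

\begin{proof}
A set of finite $\haus^k$-measure on which $\Theta=0$ is $\mu_0$-null \cite[Theorem 6.9]{mattila}. Since $F$ is $\sigma$-finite, $\Theta>0$ holds $\mu_0$-almost everywhere, and Preiss's theorem applies.
\end{proof}

On the sphere, the tight bound on $\Theta$ comes from the heat kernel of $\mathbb S^k$. Its convexity was used in a similar way for minimal submanifolds by Cheng, Li and Yau~\cite{cly1984}.

\begin{proposition}
\label{proposition:sphere}
A persistent set $F\subseteq\mathbb S^n$ satisfies $\rect_k(F)\ge w_k$. If equality holds, then $F$ contains a great $k$-sphere.
\end{proposition}

\begin{proof}
Assume that $\rect_k(F)<\infty$ and take a diffusion from Lemma~\ref{lemma:duality}(b). Let $K^m_t(c)>0$ be the heat kernel of $\mathbb S^m$, written as a function of the cosine $c$ of the distance. Differentiating its expansion in Gegenbauer polynomials gives the classical identity $\partial_cK^m_t=2\pi e^{-mt}K^{m+2}_t$. Hence $K=K^k$ satisfies $K'>0$ and $K''>0$ on $[-1,1]$. It solves $\partial_tK=(1-c^2)K''-kcK'$ and tends uniformly to $1/w_k$ as $t\to\infty$.

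Fix $p\in\mathbb S^n$. The function $c=\langle x,p\rangle$ has Hessian $-c$ times the metric, so
\[
L_PK_{s+t}(c)=K''_{s+t}(c)\,\epsilon_p,\qquad\text{where }\epsilon_p(x,P)=1-\langle x,p\rangle^2-|Pp|^2 .
\]
Here $\epsilon_p\ge 0$ is the squared distance from $p$ to the subspace $\mathbb Rx\oplus P$. By \eqref{eq:diffusion},
\[
\int K_s(c)\,d\mu_0+\int_0^\infty\!\!\int K''_{s+t}(c)\,\epsilon_p\,dV_t\,dt=\frac1{w_k}.
\]

The kernel $K_s$ decreases with the distance and has integral $1$ over $\mathbb S^k$. So the first term is an average of the ratios $\mu_0(B_p(r))/\vol B^k_1(r)$ with respect to a probability measure in $r$. This measure concentrates at $r=0$ as $s\to+0$, so the first term tends to $\Theta(p)$. By Fatou's lemma, $\Theta(p)\le1/w_k$, and equality forces $\epsilon_p=0$ on the support of $V_t\,dt$.

With $E$ from Corollary~\ref{corollary:rectifiable}, we obtain
\[
1=\int_E\Theta\,d\haus^k\le\frac{\haus^k(E)}{w_k}\le\frac{\rect_k(F)}{w_k}.
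\]
If equality holds, then $\Theta(p)=1/w_k$ for almost all $p\in E$. Fix a point $(x,P,t)$ in the support of $V_t\,dt$. All such $p$ lie in the great $k$-sphere $\Sigma=\mathbb S^n\cap(\mathbb Rx\oplus P)$. Thus the closed set $F\cap\Sigma$ has full measure in $\Sigma$, and so $\Sigma\subseteq F$.
\end{proof}

Theorem~\ref{theorem:sphere} follows from Theorem~\ref{theorem:fiber}, Proposition~\ref{proposition:sphere} and \eqref{eq:rect}.

\section{Radial maps and the waist of balls}
\label{section:radial}

Let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Put $A=w_k/\vol B^k_\kappa(R)$ and define a homeomorphism $\rho:[0,R]\to[0,\pi]$ by
\[
\int_0^{\rho(r)}\sin^{k-1}s\,ds=A\int_0^r\sn^{k-1}s\,ds,\qquad\text{so that}\quad \rho'\Bigl(\frac{\sin\rho}{\sn r}\Bigr)^{k-1}=A .
\]
The next lemma is essentially in~\cite{ak2020}; we include a short proof.

\begin{lemma}
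\label{lemma:radial}
On $(0,R)$ we have $\rho'\ge\sin\rho/\sn r$, with strict inequality if $\kappa R^2<\pi^2$.
\end{lemma}

\begin{proof}
If $\kappa R^2=\pi^2$, then $\rho=\sqrt\kappa\,r$ and equality holds. Otherwise we must show that $D=A\sn^kr-\sin^k\rho$ is positive on $(0,R)$. We have $D(0)=0$ and $D(R)>0$, so it suffices to check the interior critical points. Since $D'=kA\sn^{k-1}r\,(\sn'r-\cos\rho)$, at such a point $\sin^2\rho=1-(\sn'r)^2=\kappa\sn^2r$. This forces $\kappa>0$. Then $D=(A-\kappa^{k/2})\sn^kr>0$, because $B^k_\kappa(R)$ has smaller volume than the whole sphere of curvature $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:ball}]
Let $\Omega\subset T_oB$ be the closed ball of radius $R$. In polar coordinates, map it to $\mathbb S^n$ by
\[
g_0(r\theta)=(\cos\rho(r),\,\theta\sin\rho(r)).
\]
The boundary goes to a single pole $p_\infty$. Let $X$ be the double of $\Omega$. Define $g:X\to\mathbb S^n$ as $g_0$ on one half and as the constant $p_\infty$ on the other; this map has degree $\pm1$. Map both halves to $Y$ by $f\circ\exp_o$. Theorem~\ref{theorem:fiber} gives $y$ such that
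\[
F=\Gamma(X_y)\cup\{p_\infty\}
\]
is persistent. Here $X_y$ is the part of $f^{-1}(y)$ in the open ball, and $\Gamma=g_0\circ\exp_o^{-1}$.

The map $\Gamma$ is a diffeomorphism from the punctured open ball onto the sphere without its poles. By Rauch's theorem, the metric of the ball is at least the model metric $dr^2+\sn^2r\,d\theta^2$. In the model metric, the singular values of $d\Gamma$ are $\rho'$ in the radial direction and $\sin\rho/\sn r$ in the others. By Lemma~\ref{lemma:radial}, the Jacobian of $\Gamma$ on any $k$-plane is therefore at most $A$. The map $\Gamma$ preserves $\sigma$-finiteness and rectifiability in both directions, so the area formula and Proposition~\ref{proposition:sphere} give
\[
w_k\le\rect_k(F)\le A\,\rect_k(X_y).
\]
Thus $\rect_k(X_y)\ge\vol B^k_\kappa(R)$, and both inequalities follow from \eqref{eq:rect}.

Now let $\kappa R^2<\pi^2$, and suppose that one of the two inequalities is an equality. Then $\rect_k(X_y)=w_k/A$ and $\rect_k(F)=w_k$, so $F$ contains a great $k$-sphere $\Sigma$. The volume of $\Gamma^{-1}(\Sigma)\subseteq X_y$ is at most $w_k/A$, so the Jacobian of $\Gamma$ along it equals $A$ away from $o$. The radial singular value is strictly the largest, hence $\Sigma$ is tangent to the meridians and passes through the poles.

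Therefore $\Gamma^{-1}(\Sigma)$ is the image under $\exp_o$ of an open linear $k$-disc of radius $R$. On it the induced metric is at least the model metric and has the same volume element, so the two metrics coincide. Its short geodesics minimize length in the model ball, and hence also in the larger metric of $B$. So the disc is totally geodesic, and its closure lies in the fiber.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:symmetric}]
The lower bounds are Theorem~\ref{theorem:ball} with $\kappa=0$ and $\kappa=-1$.

For the upper bounds, identify the symmetric space with its solvable Iwasawa group $S=\mathsf N\mathsf A$. In the first case let $S'\subseteq\mathsf A$ be a $k$-dimensional vector subgroup. In the second case let $S'=\mathsf N'\mathsf A$, where $\mathsf N'$ is the exponential of the real subspace $\mathbb R^{k-1}$ of the root space $\mathbb K^{m-1}$. The fibers of the map $S\to S/S'$ to an $(n-k)$-dimensional manifold are then totally geodesic copies of the $k$-dimensional model space of curvature $0$ or $-1$, respectively. The nearest point projection onto a fiber is $1$-Lipschitz. So each fiber meets our ball inside one of its own balls of radius $R$.
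\end{proof}

\section{Proof of the theorem for positively curved manifolds}
\label{section:positive}

In this section $M$ has sectional curvature at least $1$, and $\sigma$ is its normalized volume. By Theorem~\ref{theorem:fiber}, the map $f$ has a persistent fiber $F$. Fix a diffusion on $[0,\infty)$ with $F_0\subseteq F$, and put
\[
h_t(p)=\cos\dist(p,F_t).
\]
We are going to prove a parabolic analogue of the Heintze--Karcher tube estimate~\cite{hk1978}.

\subsection{Evolution of the distance function}

Let $x,p\in M$, $d=\dist(x,p)$ and $h=\cos d$. Identify $T_xM$ with $T_pM$ by parallel transport along a shortest geodesic from $x$ to $p$, and let $e$ be its unit tangent vector (arbitrary if $d=0$). Then
\begin{equation}
\label{eq:two-point}
\cos\dist(\exp_xa,\exp_pb)\ge Q(a,b)-o(|a|^2+|b|^2),
\end{equation}
where
\[
Q(a,b)=h+\sin d\,\langle a-b,e\rangle-\frac h2(|a|^2+|b|^2)+\langle a,b\rangle-(1-h)\langle a,e\rangle\langle b,e\rangle .
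\]
Indeed, on the round sphere $Q$ is the Taylor polynomial of the left hand side. For $0<d<\pi$, vary the geodesic by the field whose components in a parallel frame are those of the spherical Jacobi field with end values $a,b$. By the second variation formula, the length is at most the spherical distance up to second order. The case $d=0$ is immediate. If $d=\pi$, then $M$ is the round sphere by Toponogov's diameter theorem.

Taking $a=0$, we see that each $h_t$ is semiconvex. By Alexandrov's theorem it has a second order expansion almost everywhere. Its distributional Laplacian is the pointwise Laplacian $\Delta h_t$ plus a nonnegative singular measure. Also $|\nabla h_t|^2=1-h_t^2$ almost everywhere.

\begin{lemma}
\label{lemma:comparison}
Let $\epsilon\ge0$ and $\ell=k+n\epsilon^2$, and let $\Phi$ solve
\[
\partial_t\Phi=\epsilon^2\Delta\Phi+\ell\Phi-2k\epsilon,\qquad\Phi(\cdot,0)=h_0 .
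\]
Then $h_t\le\Phi(\cdot,t)$ for all $t$. Moreover, $0\le h_{t+s}\le e^{ks}h_t$ for all $s,t\ge0$.
\end{lemma}

\begin{proof}
The case $\epsilon=0$, applied to the diffusion started at time $t$, gives $-1\le h_{t+s}\le e^{ks}h_t$ for all $s$, and hence $h_t\ge0$. So we treat $\epsilon=0$ first, and may use $h_t\ge0$ when $\epsilon>0$. By approximation, we may replace the initial value of $\Phi$ by a smooth function not less than $h_0$.

We use a two-point maximum principle. Suppose the claim fails. The function $e^{-\ell t}\Phi$ is bounded, so for small $\eta>0$ the function
\[
e^{-\ell t}\bigl(\cos\dist(x,p)-\Phi(p,t)\bigr)-\eta t,\qquad (x,t)\in\mathcal F,\quad p\in M,
\]
attains a positive maximum $m$ at some $(x,t_0,p)$. By Lemma~\ref{lemma:avoidance}(b), $t_0>0$. Put $\Psi=\Phi+e^{\ell t}(m+\eta t)$. Then
\begin{equation}
\label{eq:strict}
\partial_t\Psi\ge\epsilon^2\Delta\Psi+\ell\Psi-2k\epsilon+\eta ,
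\end{equation}
and $\cos\dist(x',p')\le\Psi(p',t)$ for all $(x',t)\in\mathcal F$ and $p'\in M$, with equality at $(x,t_0,p)$.

Use the notation of \eqref{eq:two-point} for these $x$ and $p$, so that $h=\Psi(p,t_0)\ge h_{t_0}(p)$. In particular, $d<\pi$ if $\epsilon>0$. Taking $a=0$ in \eqref{eq:two-point}, we obtain $\nabla\Psi=-e\sin d$ and $\nabla^2\Psi+hI\ge0$ at $(p,t_0)$. For $\delta>0$ define
\[
u(\exp_xa,t)=Q(a,\epsilon a)-\Psi(\exp_p\epsilon a,t)-\delta|a|^2 .
\]
By \eqref{eq:two-point}, $u|_{\mathcal F}$ has a local maximum at $(x,t_0)$, and $\nabla u=e\sin d$ there. Lemma~\ref{lemma:avoidance}(c) gives a plane $P$ with $L_Pu\ge0$ and $\sin d\cdot Pe=0$. In every case $\epsilon(1-h)Pe=0$, so the last term of $Q$ does not contribute to $\tr_P\nabla^2u$. Thus $L_Pu\ge0$ reads
\[
\partial_t\Psi\le kh-2k\epsilon+\epsilon^2\tr_P(\nabla^2\Psi+hI)+2k\delta\le\epsilon^2\Delta\Psi+\ell\Psi-2k\epsilon+2k\delta .
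\]
This contradicts \eqref{eq:strict} when $2k\delta<\eta$.
\end{proof}

Suppose that $h=h_t$ has a second order expansion at $p$. Then the heat semigroup satisfies $e^{\theta\Delta}h(p)=h(p)+\theta\Delta h(p)+o(\theta)$. Applying Lemma~\ref{lemma:comparison} from time $t$ with the constant $\epsilon=h(p)$, we obtain
\begin{equation}
\label{eq:dini}
\limsup_{s\to+0}\frac{h_{t+s}-h_t}s\le h^2\Delta h+nh^3-kh\qquad\text{at the point }p.
\end{equation}
For every $t$ this holds at almost every $p$. The lemma also shows that $h_t-kt$ does not increase in $t$.

\subsection{Volume of the neighborhoods}

\begin{proposition}
\label{proposition:neighborhoods}
For all $t\ge0$ and $r>0$ we have $\sigma(\nu_r(F_t))\ge\vol\nu_r(\mathbb S^k)/\vol\mathbb S^n$.
\end{proposition}

\begin{proof}
It suffices to treat $t=0$. Since $h_t\ge0$, we have $\nu_{\pi/2}(F_t)=M$, so we may assume $r<\pi/2$. For $c\in(0,1)$ put
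\[
v(c,t)=\sigma\{h_t\ge c\},\qquad J(c)=c^k(1-c^2)^{(n-k-2)/2},\qquad \xi(c)=\int_c^1J\Big/\int_0^1J .
\]
With $c=\cos r$, the assertion is $v(c,0)\ge\xi(c)$.

The ratio $\sigma(\nu_r(F_t))/\vol B^n_1(r)$ does not increase in $r$. For finite sets this is the Bishop--Gromov inequality applied to the star-shaped Voronoi cells, and it passes to closed sets by approximation. Consequently $v$ is continuous in $c$, and $v(c,t)\to1$ as $c\to0$ uniformly in $t$.

Let $\phi\ge0$ be a smooth function with compact support in $(0,1)$, and put $\psi(c)=c^2\phi(c)$ and
\[
I(t)=\int_0^1\phi(c)v(c,t)\,dc=\int_M\Bigl(\int_0^{h_t}\phi\Bigr)d\sigma .
\]
For a suitable constant $C'$, the function $I(t)-C't$ does not increase. So the distributional derivative of $I$ is at most its almost everywhere derivative. We bound the latter by Fatou's lemma and \eqref{eq:dini}, and then integrate by parts, using the sign of the singular part of the Laplacian:
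\[
I'(t)\le\int_M\psi(h)\Bigl(\Delta h+nh-\frac kh\Bigr)d\sigma\le-\int_M U(h)\,d\sigma=-\int_0^1U'(c)v(c,t)\,dc ,
\]
where
\[
U=(1-c^2)\psi'+\Bigl(\frac kc-nc\Bigr)\psi=J^{-1}\bigl(c^2(1-c^2)J\phi\bigr)' .
\]
This says that $\partial_tv+c^2(1-c^2)J\,\partial_c(J^{-1}\partial_cv)\le0$ in the sense of distributions. Taking $\xi$ as the variable instead of $c$, we get
\begin{equation}
\label{eq:backward}
\partial_tv+a(\xi)\,\partial_\xi^2v\le0 ,
\end{equation}
where $a$ is smooth and positive on $(0,1)$.

Put $\bar v(\xi,t)=\int v(\xi,t+s)\omega(s)\,ds$, where $\omega$ is a smooth probability density with compact support in $(0,\delta)$. Then $\bar v$ and $\partial_t\bar v$ are continuous. For each $t\ge0$, the function $\bar v$ satisfies \eqref{eq:backward} as a distribution in $\xi$.

Suppose that $\bar v(\xi_0,0)<\xi_0-2\eta$ for some $\xi_0$ and some $\eta>0$. For $\epsilon>0$ consider
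\[
W=\bar v-\xi+\eta\,\xi(1-\xi)+\epsilon t .
\]
On the nonempty set $\{W\le-\eta\}$ we have $\xi\ge\eta$, $\bar v\le1-\eta$ and $t\le1/\epsilon$. Since $\bar v\to1$ uniformly as $\xi\to1$, on this set $\xi$ stays in a compact subinterval of $(0,1)$ that does not depend on $\epsilon$. Choose $\epsilon$ such that $\epsilon<\eta a$ on this subinterval.

The function $W$ attains its minimum at some $(\xi_1,t_1)$, and $\partial_t\bar v\ge-\epsilon$ there. By \eqref{eq:backward}, near $\xi_1$ we have $\partial_\xi^2W(\cdot,t_1)\le2\epsilon/a-2\eta<0$. So $W(\cdot,t_1)$ is strictly concave near an interior minimum, which is absurd. Hence $\bar v(\xi,0)\ge\xi$ for all $\xi$.

Finally, $h_s\le e^{ks}h_0$ gives $v(e^{-k\delta}c,0)\ge v(c,s)$ for $s\le\delta$, and therefore $v(e^{-k\delta}c,0)\ge\xi(c)$. It remains to let $\delta\to+0$.
\end{proof}

Since $F_0\subseteq F$, this proves the first inequality of Theorem~\ref{theorem:positive}.

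\subsection{The Hausdorff measure}

By \eqref{eq:rect}, it remains to show that $\rect_k(F)\ge w_k\vol M/w_n$. Assume that $\rect_k(F)<\infty$. Take a countably rectifiable Borel set $E\subseteq F$ with $\haus^k(E)=\rect_k(F)$. Up to a null set, it contains every other countably rectifiable subset of $F$.

We first prove an analogue of Brakke's clearing out lemma: there are $C_1,c_1>0$, depending only on $M$, such that
\begin{equation}
\label{eq:clearing}
\haus^k\bigl(E\cap B_x(C_1\sqrt t)\bigr)\ge c_1t^{k/2}\quad\text{for all }0<t\le1\text{ and }x\in F_t .
\end{equation}
By Lemma~\ref{lemma:avoidance}(a), a supersolution that is positive on $F\times\{0\}$ is positive at $(x,t)$. So Lemma~\ref{lemma:duality}(a) gives a diffusion $\mu'_s$, $s\in[0,t]$, such that $\supp\mu_0'\subseteq F$ and $\mu_t'$ is the unit mass at $x$. The supersolution $|p-x|^2+Cs$ shows that $\int|p-x|^2d\mu'_0(p)\le Ct$. Hence at least half of $\mu'_0$ lies in $B_x(C_1\sqrt t)$ for a suitable $C_1$. On the other hand, $\mu'_0\le Ct^{-k/2}\haus^k|_E$ by Lemma~\ref{lemma:density} and Corollary~\ref{corollary:rectifiable}. This proves \eqref{eq:clearing}.

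Now fix $\Lambda,\delta>0$ and a tame set $E'\subseteq E$ with $\haus^k(E\setminus E')\le\delta$. Among the points $x\in F_t$ farther than $C_1\sqrt t$ from $E'$, choose a maximal family for which the balls $B_x(C_1\sqrt t)$ are disjoint. By \eqref{eq:clearing}, it has at most $\delta/(c_1t^{k/2})$ members. So for $r=\Lambda\sqrt t$ we have
\[
\vol\nu_r(F_t)\le\vol\nu_{r+C_1\sqrt t}(E')+\frac{\delta}{c_1t^{k/2}}\,v_n\bigl(r+2C_1\sqrt t\bigr)^n .
\]
Divide by $v_{n-k}r^{n-k}$, apply Proposition~\ref{proposition:neighborhoods} to the left hand side, and let $t\to+0$. The Minkowski content of $E'$ is $\haus^k(E')\le\rect_k(F)$, so
\[
\frac{w_k\vol M}{w_n}\le\Bigl(1+\frac{C_1}\Lambda\Bigr)^{n-k}\rect_k(F)+\frac{v_n(\Lambda+2C_1)^n}{c_1v_{n-k}\Lambda^{n-k}}\,\delta .
\]
Letting first $\delta\to+0$ and then $\Lambda\to\infty$ completes the proof of Theorem~\ref{theorem:positive}. \qed

\end{document}
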